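\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Geodesics, distance and heat kernels]{Normal geodesics, subanalytic
distance and sharp heat kernel bounds on complex Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Complex Lie group, holomorphic distribution, abnormal minimizer,
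subanalytic, heat kernel}
\subjclass{Primary 53C17; Secondary 22E30, 32B20, 35K08}

\begin{abstract}
We study bracket generating holomorphic distributions with real analytic
metrics, in particular left invariant structures on complex Lie groups. We
prove that every length minimizer is a normal geodesic, hence real analytic,
and that the distance is subanalytic whenever it is complete. There is no
restriction on the step or the rank, and abnormal minimizers may be present.
Both statements are false for real analytic distributions. On every complex
Lie group we also bound the Hermitian subelliptic heat kernel from below with
the exact Gaussian exponent. For the approximations to an infinite-dimensional
Heisenberg type group the correction factor in this bound is independent of
the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s.1}

The theory of square integrable holomorphic functions on a complex Lie group
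is built on two geometric objects: the heat kernel, which defines the norm,
and the distance, which controls the growth of the functions. Both are
obtained from the map that sends a path in the Lie algebra to the endpoint of
its development in the group. This map is holomorphic. We show that, for this
reason, the best known pathologies of sub-Riemannian minimizers and distances
do not occur on complex groups. The results are stated first, and are compared
with earlier work in Subsection \ref{s.1.2}.

\subsection{Statements of the main results}\label{s.1.1}

\subsubsection{Holomorphic distributions and complex groups}

\begin{df}\label{d.1.1}
A \textbf{holomorphic sub-Riemannian manifold} is a connected complex manifold
$M$, of complex dimension $n$, with a bracket generating holomorphic subbundle
$\cD\subset TM$ and a real analytic Euclidean metric $|\cdot|$ on the real
bundle underlying $\cD$. The metric need not be Hermitian.
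\end{df}

A \emph{horizontal path} is an absolutely continuous $\gamma:[0,1]\to M$ which
is tangent to $\cD$ and has finite energy
$J(\gamma):=\int_0^1|\dot\gamma|^2dt$. The infimum of $J$ over the horizontal
paths from $x$ to $y$ is $d(x,y)^2$, and a \emph{minimizer} is a path
attaining it. Thus minimizers are the shortest paths, run at constant speed.
Let $E(\gamma):=\gamma(1)$ be the endpoint map on the paths with a fixed
initial point. A minimizer $\gamma$ is \emph{normal} if
$J'(\gamma)=\lambda\circ E'(\gamma)$ for some real covector $\lambda$, or
equivalently if it is the projection of a solution of the Hamiltonian geodesic
equations. It is \emph{abnormal} if $E'(\gamma)$ is not onto. A minimizer may
be both; one which is not normal is called \emph{strictly abnormal}. We refer
to \cite{ABB} for this background.

\begin{nota}\label{n.1.2}
Let $G$ be a connected complex Lie group of complex dimension $n$, and let
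$\mathfrak h$ be a complex subspace which generates its Lie algebra
$\mathfrak g$ and carries a Hermitian inner product. By left translation $G$
becomes a complete holomorphic sub-Riemannian manifold. We write
$d(x):=d(\mathbf e,x)$. We call $G$ a \emph{complex Carnot group} if it is
simply connected and $\mathfrak h$ is the first layer of a stratification
$\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$.
\end{nota}

Other examples of Definition \ref{d.1.1} include holomorphic jet spaces and,
when it is bracket generating, the horizontal distribution of a period domain.

\subsubsection{The normality theorem}

\begin{thm}[Normality]\label{t.normal}
On a holomorphic sub-Riemannian manifold every minimizer is normal. In
particular, minimizers are real analytic on the closed interval $[0,1]$ and
do not branch.
\end{thm}

This theorem is proved in Section \ref{s.4}.

\subsubsection{The subanalyticity theorem}

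A subset of a real analytic manifold is \emph{subanalytic} if it is locally
the projection of a relatively compact set defined by finitely many analytic
equations and inequalities. A continuous function is subanalytic if its graph
is; see \cite{BM}.

\begin{thm}[Subanalyticity]\label{t.sub}
If $M$ is a complete holomorphic sub-Riemannian manifold, then $d$ is
subanalytic on all of $M\times M$, including the diagonal.
\end{thm}

The proof, in Sections \ref{s.5} and \ref{s.6}, shows that the minimizers
with endpoints in a compact set lie in finitely many compact, finite
dimensional, real analytic families of paths.

\begin{cor}\label{c.sub}
Let $M$ be as in Theorem \ref{t.sub} and let $x\in M$.
\begin{enumerate}
\item There is a closed subanalytic set $\Sigma$ of real codimension at least
one such that $d(x,\cdot)$ is real analytic on $M\setminus\Sigma$, and each
$y\notin\Sigma$ is joined to $x$ by exactly one minimizer, which is not
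abnormal. In particular the minimizing Sard conjecture holds on $M$.
\item The closed balls and the spheres centered at $x$ are homeomorphic to
finite polyhedra. Only finitely many topological types occur as the radius
ranges over a bounded interval.
\end{enumerate}
\end{cor}

\subsubsection{The heat kernel bounds}

In the setting of Notation \ref{n.1.2}, let $\{e_j\}$ be an orthonormal basis
of $\mathfrak h$ and put
$L:=\sum_j(\widetilde{e_j}^{\,2}+\widetilde{ie_j}^{\,2})$, where the tilde
denotes the left invariant vector field. Let $g(t)$ be the diffusion generated
by $L/4$ with $g(0)=\mathbf e$. By H\"ormander's theorem $g(t)$ has a smooth
density $\rho_t$ relative to right Haar measure.

\begin{thm}[Gaussian lower bound]\label{t.heat}
There is a constant $C$ such that
\begin{equation}\label{e.heat}
\rho_t(x)\geq C^{-1}t^{-n}e^{-C(t+d(x))}\,e^{-d(x)^2/t}
\quad\text{for all }t>0,\ x\in G.
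\end{equation}
If $G$ is nilpotent, $e^{-C(t+d(x))}$ may be replaced by $(1+t+d(x))^{-C}$.
If $G$ is a complex Carnot group and $\kappa:=\sum_jj\dim_\CC\mathfrak g_j$,
then
\begin{equation}\label{e.carnot}
C^{-1}\Big(1+\frac{d(x)^2}t\Big)^{-C}\leq
t^{\kappa}e^{d(x)^2/t}\rho_t(x)\leq C\Big(1+\frac{d(x)^2}t\Big)^{C}.
\end{equation}
\end{thm}

The upper bound in Eq.~\eqref{e.carnot} is due to Sikora \cite{Sik}. The
factor $t^{-n}e^{-d(x)^2/t}$ in Eq.~\eqref{e.heat} is the true order of
$\rho_t(x)$ as $t\to0$ when $x$ is off the cut locus \cite{BA}.

The method is dimension free. Let $H$ be a separable complex Hilbert space,
$\mathbf C$ a Hermitian space of finite dimension $l\geq1$, and
$\omega:H\times H\to\mathbf C$ a skew complex bilinear form with finite
Hilbert--Schmidt norm $\|\omega\|_2$. The Heisenberg type group of Driver and
Gordina \cite{DG} is approximated by the groups $G_P:=PH\times\mathbf C$,
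where $P$ is an orthogonal projection of finite rank and
$(a,c)(a',c')=(a+a',c+c'+\frac12\omega(a,a'))$. Take $\mathfrak h$ to be the
whole Lie algebra of $G_P$. Let $d_P$ be the distance to $\mathbf e$ and
$\rho_t^P$ the heat kernel relative to Lebesgue measure.

\begin{thm}[Heisenberg type groups]\label{t.heis}
For all $P$, $t>0$ and $x\in G_P$,
\[
\rho_t^P(x)\geq
\Big(1+\frac{\|\omega\|_2^2}{4l}\big(t+d_P(x)^2\big)\Big)^{-l}
\frac{e^{-d_P(x)^2/t}}{(\pi t)^{\dim_\CC G_P}}.
\]
\end{thm}

Equality holds when $\omega=0$. Theorems \ref{t.heat} and \ref{t.heis} are
proved in Section \ref{s.7}.

\subsection{Discussion}\label{s.1.2}

Holomorphic functions on $G$ satisfy the Bargmann type bound
$|f(x)|^2\leq e^{d(x)^2/t}\int|f|^2\rho_t$. This is due to Driver and Gross
\cite{DGr} when $\mathfrak h=\mathfrak g$ and to Driver, Gross and
Saloff-Coste \cite{DGS} in general. Infinite-dimensional versions are in
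\cite{DG,GM}. The holomorphic chaos expansion of \cite{DG}, which exhibits
$f(g(t))$ as a holomorphic function of the driving path, was the starting point
of the present paper. Here we apply that holomorphy to $d$ and $\rho_t$
themselves rather than to the function spaces. Theorem \ref{t.heat} shows that
the exact exponent in the Bargmann bound is already present in the density.

The question whether all minimizers are normal goes back to Strichartz
\cite{Str}. For real distributions Montgomery \cite{Mon} answered it in the
negative, and Gol\'e and Karidi \cite{GK} gave a counterexample in a Carnot
group. Minimizers have no corners \cite{HL}, and for analytic structures they
are analytic on an open dense set of times \cite{Sus}. However, they need not
be smooth \cite{CJM}. In real Carnot groups they can branch \cite{RSS}, and
their velocity can have an arbitrarily small H\"older exponent \cite{CLN}.
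Subanalyticity also fails, already for the flat Martinet structure
\cite{ABCK}, and generically at the diagonal when the dimension is large
compared with the rank \cite{AG}. The general positive results on normality and
subanalyticity \cite{Ag1,AS,AG,CJT} assume step two, genericity, or a similar
condition which keeps the abnormal minimizers under control. They do not cover
complex Carnot groups of arbitrary step. For the minimizing Sard conjecture
see \cite[Problem III]{Ag2}. We know of no earlier treatment of these questions
for holomorphic distributions.

For heat kernels, L\'eandre \cite{Lea} proved the lower bound on the
logarithmic scale. On Carnot groups Varopoulos \cite{Var} proved it with
$(1+\varepsilon)d^2$ in place of $d^2$. Barilari, Boscain and Neel \cite{BBN}
obtained the exact exponent in small time between points which are not joined
by abnormal minimizers. Theorem \ref{t.heat} needs no such hypothesis.

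\begin{ex}\label{ex.martinet}
Declare $\partial_1$ and $\partial_2+x_1^2\partial_3$ orthonormal. On $\RR^3$
this is the structure of \cite{ABCK}, whose spheres about $0$ are not
subanalytic. On $\CC^3$, with the corresponding Hermitian metric, the line
$t\mapsto(0,t,0)$ is still an abnormal minimizer, yet the spheres are
subanalytic. Competitors of this line satisfy $\int x_1^2\,dx_2=0$. For graphs
over the line this forces $x_1=0$ in the real case, while in the complex case
it defines a singular hypersurface.
\end{ex}

The example is typical. Every fiber of $E$ has codimension exactly $n$, and so
is locally a branched cover of a Hilbert space with finitely many sheets.
Averaging over the sheets replaces the implicit function theorem and leads to
Theorem \ref{t.normal}. Theorem \ref{t.sub} is proved by induction on the
number of sheets, and Theorem \ref{t.heat} by running Brownian motion inside a
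fiber.

Several of the tools are classical. Analytic sets of finite codimension in
Banach spaces were described as branched covers by Ramis \cite{Ram}, and
Section \ref{s.2} is a version of that theory. The pattern of the induction
(center the roots, divide by a monomial, split) is that of the Newton--Puiseux
algorithm and of resolution of singularities as in \cite{BM}. Compactness of
the set of minimizers was brought to bear on subanalyticity by Agrachev
\cite{Ag1}. The use of a martingale confined to a complex variety to prove a
Gaussian inequality is related to Klartag's argument in \cite{Kla}.

\section{Multivalued holomorphic maps}\label{s.2}

In this section $V$ is a finite dimensional Hermitian space, $X$ is a complex
Banach space and $W$ is a separable complex Hilbert space. Recall that a map
on an open subset of $X$ is holomorphic if and only if it is locally bounded
and holomorphic on complex lines.

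Let $V^{(m)}$ be the space of unordered $m$-tuples $\sigma=[v_1,\dots,v_m]$ in
$V$. Put $|\sigma|:=\max_j|v_j|$ and $s_k(\sigma):=\sum_jv_j^{\otimes k}$.
Newton's identities, applied to linear functions of the $v_j$, show that the
power sums $s_1,\dots,s_m$ determine $\sigma$ and that
\begin{equation}\label{e.newton}
|\sigma|\leq C_0\max_{k\leq m}|s_k(\sigma)|^{1/k},\qquad C_0=C_0(m,V).
\end{equation}
Hence $(s_1,\dots,s_m)$ is a homeomorphism of $V^{(m)}$ onto a closed set.

\begin{df}
A map $\sigma$ from an open subset of $X$ to $V^{(m)}$ is an
\textbf{$m$-valued holomorphic map} if $s_1\circ\sigma,\dots,s_m\circ\sigma$
are holomorphic. We denote its values, in any order, by $v_j(w)$. Its
\emph{graph} is $\{(v,w):v\in\sigma(w)\}$.
\end{df}

\begin{lem}\label{l.basic}
Let $\sigma$ be an $m$-valued holomorphic map defined near $0\in X$.
\begin{enumerate}
\item If $X=\CC$ and $q=m!$, there are holomorphic germs $a_j$ such that
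$\sigma(t^q)=[a_1(t),\dots,a_m(t)]$.
\item If $f$ is holomorphic near the graph, with values in a finite
dimensional space, then $w\mapsto[f(v_j(w),w)]_j$ is an $m$-valued holomorphic
map. In particular $\sum_jf(v_j(w),w)$ is holomorphic, and so is
$\prod_jf(v_j(w),w)$ for scalar $f$.
\item Let $a\geq1$ be an integer. If $|\sigma(\tau e)|=O(|\tau|^a)$ as
$\tau\to0$ for each $e$ in a dense subset of $X$, then
$|\sigma(w)|=O(\|w\|^a)$.
\item If $V=\CC$, $|\sigma(0)|=0$ and $\re v_j(w)\geq-C\|w\|^2$ for all $j$,
then $|\sigma(w)|=O(\|w\|^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each coordinate of a value of $\sigma$ is a root of a monic polynomial of
degree $m$ with holomorphic coefficients. By Puiseux's theorem the values of
$\sigma(t^q)$ are found among those of finitely many holomorphic germs. Some
$m$-tuple of these germs represents $\sigma(t^q)$ for uncountably many $t$.
The identity theorem for the power sums shows that it does so for all small
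$t$.

(2) The power sums in question are continuous. On a complex line with local
coordinate $\tau=t^q$ they are holomorphic in $t$ by (1), hence in $\tau$.

(3) The Taylor terms of $s_k\circ\sigma$ of degree less than $ak$ vanish on a
dense set, so they vanish. Now use Eq.~\eqref{e.newton}.

(4) Apply (1) on a line through $0$. A branch $ct^i+\cdots$ with $c\neq0$ and
$1\leq i<2q$ has real part at most $-|c||t|^i/2$ along some ray, which is
excluded. Hence (3) applies with $a=2$.
\end{proof}

If $v_0\in\sigma(w_0)$, then the values of $\sigma(w)$ which tend to $v_0$ as
$w\to w_0$ form a multivalued holomorphic map near $w_0$, called the
\emph{cluster} at $(v_0,w_0)$. To see this, use item (2) with
$f=v^{\otimes k}$ near $v_0$ and $f=0$ near the other points of $\sigma(w_0)$.

\begin{lem}\label{l.cover}
Let $Z$ be the zero set of a holomorphic map from a neighborhood of
$0\in V\times X$ to $\CC^N$. Suppose that
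\begin{enumerate}
\item[(a)] $0$ is an isolated point of $Z\cap(V\times\{0\})$;
\item[(b)] near $0$, the fibers of the projection $Z\to X$ have at most $m$
points;
\item[(c)] for all finite dimensional subspaces $S\subset X$ containing a fixed
one, $Z\cap(V\times S)$ has dimension at least $\dim S$ at each of its points.
\end{enumerate}
Then near $0$ the set $Z$ is the graph of an $m'$-valued holomorphic map, with
$1\leq m'\leq m$.
\end{lem}

\begin{proof}
Choose small balls $B_V\subset V$ and $B\subset X$ about $0$ such that $Z$
meets $\overline{B_V}\times\{0\}$ only at $0$ and misses
$\partial B_V\times B$. Replace $Z$ by $Z\cap(B_V\times B)$. Let $m'$ be the
largest cardinality of a fiber, attained over $a\in B$.

Let $S\ni a$ be as in (c). The projection $Z\cap(V\times S)\to B\cap S$ is
proper with finite fibers, so its source has pure dimension $\dim S$. Such a
projection is an analytic cover \cite[\S\S3--4]{Chi}. That is, it is an
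unbranched covering over the complement of a proper analytic subset, the
unbranched part is dense, and the symmetric functions of the sheets extend
holomorphically. The number of sheets is the largest cardinality of a fiber.
So $Z\cap(V\times S)$ is the graph of an $m'$-valued holomorphic map
$\sigma_S$. Near $a$ its values are distinct and therefore determined by $Z$.
By the identity theorem the maps $\sigma_S$ are compatible. They define a
bounded map on $B$ which is holomorphic on lines.
\end{proof}

\begin{cor}\label{c.zeros}
Let $F$ be a holomorphic map from a neighborhood of $0\in V\times X$ to
$\CC^{\dim V}$. If $F(\cdot,0)$ has an isolated zero of multiplicity $m$ at
$0$, then the zeros of $F(\cdot,w)$ near $0$, counted with multiplicity, form
an $m$-valued holomorphic map of $w$.
\end{cor}

\begin{proof}
Apply Lemma \ref{l.cover} to $F(v,w)-y$, with parameter $(y,w)$. Condition (c)
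follows by counting equations. By Rouch\'e's theorem there are $m$ zeros
counted with multiplicity, and they depend continuously on $(y,w)$. For each
$w$ and generic $y$ they are distinct. Thus $m'=m$, and the two $m$-valued
maps agree on a dense set and hence everywhere.
\end{proof}

\subsection{Weak continuity and transversality}

A map defined on a ball of $W$ is \emph{weakly continuous} if it takes
sequences converging weakly to a point of the ball to sequences converging to
the value at that point. By Cauchy's formula, the Taylor terms of a bounded
weakly continuous holomorphic map are weakly continuous. A weakly continuous
homogeneous polynomial of positive degree has arbitrarily small norm on a
suitable closed subspace of finite codimension, since otherwise it would not
tend to zero along some orthonormal sequence. We say that $\sigma(x,w)$ is
\emph{weakly continuous in $w$} if $\sigma(x,\cdot)$ is weakly continuous on a
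fixed ball about $0$ for all small $x$.

\begin{lem}\label{l.weak}
Let $B\subset W$ be a ball and $\sigma:B\to V^{(m)}$ a bounded continuous map
whose graph is weakly sequentially closed in $V\times B$. Then $\sigma$ is
weakly continuous.
\end{lem}

\begin{proof}
Let $w_\nu\rightharpoonup w$, and surround the points of $\sigma(w)$ by small
disjoint balls. We have $w+t_\nu(w_\nu-w)\rightharpoonup w$ for all choices of
$t_\nu\in[0,1]$. So for large $\nu$ all values of $\sigma$ on the segment
$[w,w_\nu]$ lie in these balls. By continuity the number of values in each
ball is constant along the segment.
\end{proof}

\begin{df}
Let $\sigma$ be an $m$-valued holomorphic map near $0\in\CC^p\times W$ with
$|\sigma(0,0)|=0$. We call $\sigma$ \textbf{transversal} if
$|\sigma(0,w)|=O(\|w\|)$ as $w\to0$.
\end{df}

\begin{lem}[Shear lemma]\label{l.shear}
Suppose that $\sigma$ is not transversal, and let $W_0$ be a dense subspace of
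$W$. Then there are $e\in W_0$ and $\lambda\in V^*$ such that, near $0$,
\[
Z':=\{(v,x,w):v\in\sigma(x,w+\lambda(v)e)\}
\]
is the graph of an $m'$-valued holomorphic map $\sigma'$ with $m'<m$. If
$\sigma$ is weakly continuous in $w$, so is $\sigma'$.
\end{lem}

\begin{proof}
By Lemma \ref{l.basic} there is $e\in W_0$ such that
$\sigma(0,t^qe)=[a_1(t),\dots,a_m(t)]$, with $a_1$ vanishing to order less than
$q$. Choose $\lambda$ so that $\lambda(a_1)$ has order less than $q$, and so
small that every $t^q-\lambda(a_j(t))$ has order at most $q$. The function
\[
\Delta(\tau,x,w):=\prod_j\big(\tau-\lambda(v_j(x,w+\tau e))\big)
\]
is holomorphic, and $\Delta(\cdot,0,0)$ has a zero of order $m_1<m$ at $0$. For
small $(x,w)$, the function $\Delta(\cdot,x,w)$ therefore has $m_1$ zeros in a
fixed small disc. Suppose that $i$ distinct points $v$ of the fiber of $Z'$
over $(x,w)$ satisfy $\lambda(v)=\tau_0$. Near $\tau_0$ the function $\Delta$
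splits into holomorphic factors indexed by clusters, and $i$ of them vanish at
$\tau_0$. Thus near $0$ the fibers of $Z'$ have at most $m_1$ points, and the
fiber over $(0,0)$ is $\{0\}$.

The graph of $\sigma$ is the zero set of the coefficients of the polynomial
$\xi\mapsto\prod_j\xi(v-v_j)$ on $V^*$. Over a finite dimensional subspace $S$
it projects to $S$ by an open map, so its dimension is everywhere at least
$\dim S$. When $e\in S$, the set $Z'\cap(V\times S)$ is the image of that graph
under a linear automorphism. Hence Lemma \ref{l.cover} applies to $Z'$. The
last assertion follows from Lemma \ref{l.weak}.
\end{proof}

\subsection{Fibers of open maps}

\begin{lem}\label{l.slice}
Let $\cU$ be a complex Hilbert space and $\cU_0$ a dense subspace. Let $F$ be an
open holomorphic map from a neighborhood of $0\in\cU$ to $\CC^n$, with
$F(0)=0$. Then there is an $n$-dimensional subspace $V\subset\cU_0$ such that
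$0$ is an isolated zero of $F|_V$.
\end{lem}

\begin{proof}
Put $F^k:=(F_1,\dots,F_k)$. Suppose that $0\leq k<n$, that $V\subset\cU_0$ has
dimension $k$, and that $0$ is an isolated zero of $F^k|_V$. This holds
trivially for $k=0$. For $w\in V^\perp$ and $y=(y',y_{k+1})\in\CC^{k+1}$, let
$v_j(y',w)$ be the small solutions of $F^k(v+w)=y'$. By Corollary
\ref{c.zeros},
\[
P(y,w):=\prod_j\big(y_{k+1}-F_{k+1}(v_j(y',w)+w)\big)
\]
is holomorphic. It vanishes exactly when $F^{k+1}(v+w)=y$ has a small solution
$v\in V$.

We claim that $P(0,\cdot)\not\equiv0$. Let $P_i$ be the first term, in the
expansion of $P$ by degree in $y$, which is not identically zero. Choose $y^0$
and a small $w^0$ with $P_i(y^0,w^0)\neq0$. Then $P(\tau y^0,w)\neq0$ for all
$w$ near $w^0$ and all small $\tau\neq0$. If $P(0,w^0)=0$, then $F^{k+1}$ has a
zero $v^0+w^0$, and near this zero it omits the values $\tau y^0$. This
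contradicts openness and proves the claim.

Since $\cU_0\cap V^\perp$ is dense in $V^\perp$, it contains a vector $e$ with
$P(0,\tau e)\not\equiv0$. Then $0$ is an isolated zero of $F^{k+1}$ on
$V+\CC e$, and the induction continues.
\end{proof}

\section{The endpoint map}\label{s.3}

This section collects standard facts; compare \cite{ABB}. Let $k$ be the
complex rank of $\cD$ and $\cU:=L^2([0,1];\CC^k)$. Given a horizontal path
$\gamma_0$, cut $[0,1]$ into finitely many intervals on each of which
$\gamma_0$ stays in a chart with a holomorphic frame $X_1,\dots,X_k$ of $\cD$.
A nearby horizontal path is described by its initial point $x$ and its
\emph{control} $u\in\cU$, where $\dot\gamma=\sum_iu_iX_i(\gamma)$. Let
$(x_0,u_0)$ correspond to $\gamma_0$.

\begin{df}
A bounded real quadratic form $Q$ on a Hilbert space is a \textbf{Legendre
form} if $\liminf Q(u_\nu)>0$ for every weakly null sequence of unit vectors.
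\end{df}

This property survives linear changes of variable and the addition of weakly
continuous forms. By testing on orthonormal sequences one sees that a Legendre
form on a complex Hilbert space is coercive on some closed complex subspace of
finite codimension.

\begin{prop}\label{p.end}
On a ball about $(x_0,u_0)$:
\begin{enumerate}
\item the path $\gamma$, in the uniform norm, is a holomorphic and weakly
continuous function of $(x,u)$, and hence so is $E(x,u)=\gamma(1)$;
\item each map $E(x,\cdot)$ is open;
\item $J$ is real analytic, and the Hessian of $J(x_0,\cdot)$ at $u_0$ is a
Legendre form.
\end{enumerate}
\end{prop}

\begin{proof}
(1) On each interval, $\gamma$ solves an integral equation which is holomorphic
in $(\gamma,x,u)$. Its linearization in $\gamma$ is the identity plus a
Volterra operator, so the implicit function theorem gives holomorphy. If the
controls converge weakly, the paths are equicontinuous and every uniform limit
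solves the limiting equation. Uniqueness gives weak continuity.

(2) Run the last piece of a path slightly faster, so that it ends at time
$1-\delta$, and then let it rest. As $\delta\to0$ the new control tends to the
old one in $\cU$. For fixed $\delta$, every point within distance $\eta$ of the
endpoint can be reached during $[1-\delta,1]$ with a control of norm
$O(\eta)$. These points form a neighborhood of the endpoint by the
Chow--Rashevskii theorem.

(3) In real coordinates $J=\int_0^1\langle a(\gamma)u,u\rangle\,dt$, where $a$
is positive definite and real analytic in each chart. So $J$ is real analytic.
Its quadratic term in the direction $h$ is
$\int_0^1\langle a(\gamma_0)h,h\rangle\,dt$ plus terms which contain the first
or second variation of $\gamma$. By (1), these variations tend uniformly to
zero as $h\rightharpoonup0$.
\end{proof}

A change of frame multiplies $u(t)$ by a holomorphic matrix function of
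$\gamma(t)$. So the coordinates $(x,u)$ make the set $\mathcal P$ of horizontal
paths, with its $H^1$ topology, a complex Hilbert manifold.

We also need the usual form of the multiplier rule. In real coordinates,
consider a system $\dot z=f_0(t,z)+f(z)u$ with $z(0)$ fixed and cost
$J=\int_0^1\langle a(z)u,u\rangle\,dt$. Given a control $u$ and a covector
$\lambda$, let $p$ solve the linear equation
\begin{equation}\label{e.adjoint}
\dot p=-p\,\partial_z\big(f_0(t,z)+f(z)u\big)
+\partial_z\langle a(z)u,u\rangle,\qquad p(1)=\lambda.
\end{equation}
Let $\delta z$ be the first variation of $z$ in the direction $h$.
Differentiating $p\,\delta z$ gives
$J'(u)h-\lambda\,\delta z(1)=\int_0^1(2\langle a(z)u,h\rangle-pf(z)h)\,dt$.
Therefore $u$ is a critical point of $J-\lambda z(1)$ if and only if
\begin{equation}\label{e.max}
2a(z)u=f(z)^{\rm tr}p^{\rm tr}\quad\text{almost everywhere.}
\end{equation}
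For the system $\dot\gamma=\sum u_iX_i(\gamma)$, Eqs.~\eqref{e.adjoint} and
\eqref{e.max} are the Hamiltonian geodesic equations on $T^*M$. They do not
depend on the chart or the frame.

\section{The normality theorem}\label{s.4}

\subsection{A multiplier rule at singular points}

\begin{prop}\label{p.mult}
Let $F$, $\cU$ and $\cU_0$ be as in Lemma \ref{l.slice}. Let $J$ be a real
function, differentiable at $0$, whose restriction to $F^{-1}(0)$ has a local
minimum at $0$. Among the subspaces $V\subset\cU_0$ given by that lemma, choose
one for which the multiplicity $m$ of $F|_V$ at $0$ is least. For small
$h\in\cU$, let $\bar v(h)\in V$ be the mean of the $m$ small zeros of
$v\mapsto F(v+h)$. Then $\bar v$ is holomorphic, and:
\begin{enumerate}
\item $J'(0)h=0$ whenever $\bar v'(0)h=0$;
\item there is $N\geq1$ such that $\bar v'(0)h=0$ whenever the map
$V\ni v\mapsto F'(v)h$ is $O(|v|^N)$.
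\end{enumerate}
\end{prop}

\begin{proof}
Holomorphy follows from Corollary \ref{c.zeros}. Let $\sigma(y,w)$ consist of
the small solutions $v$ of $F(v+w)=y$, where $w\in V^\perp$. We claim that
$\sigma$ is transversal. If not, Lemma \ref{l.shear} gives
$e\in\cU_0\cap V^\perp$ and $\lambda\in V^*$ such that, near $0$, the
restriction of $F$ to $\{v+\lambda(v)e:v\in V\}$ takes each value fewer than
$m$ times. This contradicts the choice of $V$.

It follows that the zeros $v_j(h)$ of $F(\cdot+h)$ are $O(\|h\|)$ for
$h\in\cU$. Averaging the inequalities $J(h+v_j(h))\geq J(0)$ over $j$, we find
\[
J'(0)\big(h+\bar v'(0)h\big)\geq-o(\|h\|).
\]
The left side is real linear in $h$, so it vanishes. This proves (1).

By the Nullstellensatz there is $N$ such that every germ on $V$ which is
$O(|v|^N)$ lies in the ideal generated by the components of $F|_V$. For $h$ as
in (2) we thus have $F'(v)h=A(v)F(v)$ with a holomorphic matrix $A$. Hence
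\[
(I-\tau A(v))F(v+\tau h)=F(v)+\tau^2R(v,\tau)
\]
with $R$ holomorphic. The first factor is invertible for small $\tau$, so it
changes neither the zeros nor their multiplicities. The mean $S(\eta,\tau)$ of
the small zeros of $F+\eta R(\cdot,\tau)$ is holomorphic, and $S(0,\tau)=0$.
Therefore $\bar v(\tau h)=S(\tau^2,\tau)=O(|\tau|^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{t.normal}}

Subarcs of a minimizer are minimizers after an affine change of time. In the
next two lemmas $\gamma$ is a minimizer contained in one chart with a frame,
$u_0$ is its control, and $F(h):=E(\gamma(0),u_0+h)-\gamma(1)$. By Proposition
\ref{p.end}, Proposition \ref{p.mult} applies to $F$ and
$h\mapsto J(u_0+h)$.

\begin{lem}\label{l.analytic}
The control $u_0$ and the path $\gamma$ are real analytic on $[0,1]$.
\end{lem}

\begin{proof}
Let $\cU_0$ be the space of polynomial controls, and take $V$ and $N$ from
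Proposition \ref{p.mult}. For $u$ near $u_0$, let $z(t)$ be the Taylor
polynomial of degree $N-1$ at $v=0$ of the map
$V\ni v\mapsto\gamma_{u+v}(t)$, where $\gamma_{u+v}$ starts at $\gamma(0)$ and
has control $u+v$. Taking Taylor polynomials in the equation for
$\gamma_{u+v}$ gives a finite dimensional system
\[
\dot z=f_0(t,z)+f(z)u.
\]
Its coefficients are holomorphic in $z$ and polynomial in $t$, because $V$
consists of polynomials. The constant term of $z$ is $\gamma_u$, so $J$ has the
form considered in Section \ref{s.3}.

Proposition \ref{p.mult} says that $J'(u_0)$ vanishes on the kernel of the
derivative of $u\mapsto z(1)$ at $u_0$. So $u_0$ is a critical point of
$J-\lambda z(1)$ for some real covector $\lambda$. By Eq.~\eqref{e.max}, $u_0$
is an analytic function of $(z,p)$. After this substitution, $(z,p)$ solves an
ordinary differential equation on $[0,1]$ with real analytic right side.
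\end{proof}

\begin{lem}\label{l.piece}
The restriction of $\gamma$ to some interval $[a,b]$, $a<b$, is normal.
\end{lem}

\begin{proof}
For $0<t\leq1$ let $\cU_t$ be the space of controls supported in $[0,t]$. The
restriction $F|_{\cU_t}$ is open, being the endpoint map at time $t$ followed
by a local biholomorphism. Let $m(t)$ be the least multiplicity of $F|_V$ over
the $n$-dimensional subspaces $V\subset\cU_t$. By Lemma \ref{l.slice} this is
a finite integer. So there are $a<b$ with $m(a)=m(b)$. Choose
$V\subset\cU_a$ with multiplicity $m(a)$. This multiplicity is also the least
possible in $\cU_b$, so Proposition \ref{p.mult} applies in $\cU_b$ with this
$V$.

Let $h$ be supported in $[a,b]$. Then $F(v+h)=\Phi_h(A(v))$. Here $A(v)$ is the
position at time $a$ under the control $u_0+v$, and $\Phi_h+\gamma(1)$ is the
flow from time $a$ to time $1$ under $u_0+h$. Since $\Phi_h$ is a local
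biholomorphism, the zeros of $F(\cdot+h)$ are, with multiplicity, the
solutions of $A(v)=B(h):=\Phi_h^{-1}(0)$. The mean of the solutions of
$A(v)=y$ is a holomorphic function $T(y)$, by Corollary \ref{c.zeros}. Thus
\[
\bar v(h)=T(B(h)),\qquad F'(0)h=-\Phi_0'(\gamma(a))\,B'(0)h.
\]
Consequently $F'(0)h=0$ implies $\bar v'(0)h=0$, and therefore $J'(u_0)h=0$.
For such $h$ the first variation of the path vanishes outside $[a,b]$. So the
derivative of the energy of $\gamma|_{[a,b]}$ vanishes on the kernel of the
derivative of its endpoint map. This means that $\gamma|_{[a,b]}$ is normal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.normal}]
By the two lemmas, any minimizer $\gamma$ is analytic on $[0,1]$, and on some
subinterval it has a lift $p$ satisfying the differential equation
\eqref{e.adjoint} and Eq.~\eqref{e.max}. The former is linear in $p$ with
analytic coefficients. So $p$ continues analytically for as long as $\gamma$
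remains in a chart, and Eq.~\eqref{e.max} persists by the identity theorem.
Passing through finitely many overlapping charts, we extend $p$ to $[0,1]$.
\end{proof}

\begin{rem}
If the metric on $\cD$ is only $C^\infty$, the proof of Lemma \ref{l.analytic}
shows that all minimizers are $C^\infty$.
\end{rem}

\section{Reduction to finite dimensions}\label{s.5}

Normality gives no bound on the covectors of nearby minimizers, so it does not
by itself imply subanalyticity. In this section we parametrize the minimizers
by a different method.

\subsection{Tame sets}

\begin{df}
A subset of a metrizable real analytic Hilbert manifold is \textbf{tame} if it
is contained in a finite union of sets $\Phi(K)$, where $K$ is a compact cube
in a Euclidean space and $\Phi$ is real analytic near $K$. It is \textbf{tame
near} a point if its intersection with some neighborhood of the point is tame.
\end{df}

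By subdividing the cubes, in the second case we may assume that the maps
$\Phi$ take values in any prescribed neighborhood of the point. So the notion
is invariant under local analytic changes of coordinates.

\begin{lem}\label{l.compact}
Let $\cN$ be a subset of such a manifold and $f:\cN\to[0,\infty)$. Suppose that
every sequence in $\cN$ along which $f\to0$ has a subsequence converging to a
point near which $\cN$ is tame. Then $\{f<\varepsilon\}$ is tame for some
$\varepsilon>0$.
\end{lem}

\begin{proof}
The set of limits of sequences with $f\to0$ is compact, by a diagonal
argument. Cover it by finitely many open sets in which $\cN$ is tame. By the
hypothesis their union contains $\{f<\varepsilon\}$ for small $\varepsilon$.
\end{proof}

We use the following form of Hironaka's theorem \cite[Theorem 4.4]{BM}. If
$f\not\equiv0$ is real analytic near $0\in\RR^p$, there are finitely many
analytic maps $\varphi$, defined near $K:=[-1,1]^p$, such that the sets
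$\varphi(K)$ cover a neighborhood of $0$ and each $f\circ\varphi$ is a monomial
times a nonvanishing analytic function.

\begin{lem}\label{l.monomial}
Let $A_1,\dots,A_q$ be real analytic germs at $0\in\RR^p$ with values in
complex Banach spaces, not all zero, and let $k_1,\dots,k_q$ be positive
integers. There are finitely many analytic maps $\varphi$, defined near $K$,
such that the sets $\varphi(K)$ cover a neighborhood of $0$ and, for each
$\varphi$,
\[
A_i\circ\varphi=\mu^{k_i}\tilde A_i\qquad(1\leq i\leq q).
\]
Here $\mu$ is a monomial with even exponents, and the $\tilde A_i$ are analytic
near $K$ with no common zero.
\end{lem}

\begin{proof}
The scalar functions $\ell\circ A_i$, with $\ell$ a bounded linear functional,
extend holomorphically to a common complex neighborhood of $0$. Increasing
sequences of coherent ideal sheaves are stationary on compact sets
\cite[Chapter 5]{GR}. So for each $i$, finitely many of these functions, say
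$g_{ij}$, generate the same ideal sheaf as all of them on a fixed smaller
neighborhood. Put $k:=\prod k_i$ and $f:=\sum_{i,j}|g_{ij}|^{2k/k_i}$.

Apply Hironaka's theorem to $f$. The exponents which appear are even because
$f\geq0$. Compose with the substitutions $y_s\mapsto\pm y_s^{2k}$, for all
choices of signs. Then $f\circ\varphi$ is $\mu^{2k}$ times a nonvanishing
function, where $\mu$ has even exponents. For each $\ell$ we have
$|\ell\circ A_i\circ\varphi|\leq C\mu^{k_i}$ locally. Thus at every point the
Taylor coefficients of $A_i\circ\varphi$ which would obstruct division by
$\mu^{k_i}$ are annihilated by every $\ell$, and so they vanish. Finally,
$f\leq C\max_i\|A_i\|^{2k/k_i}$. Hence $\max_i\|\tilde A_i\|$ is locally
bounded below where $\mu\neq0$, and by continuity everywhere.
\end{proof}

\subsection{The reduction theorem}

\begin{df}\label{d.problem}
A \textbf{problem of degree $m$} consists of spaces $V$ and $W$ as in Section
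\ref{s.2}, an integer $p\geq0$, and:
\begin{enumerate}
\item an $m$-valued holomorphic map $\sigma(x,w)$ near $0\in\CC^p\times W$, with
values in $V$, which is weakly continuous in $w$ and has $|\sigma(0,0)|=0$;
\item a real analytic function $J(x,v,w)$ near $0\in\RR^p\times V\times W$ such
that the quadratic Taylor term $Q(v,w)$ of $J(0,\cdot,\cdot)$ is a Legendre
form.
\end{enumerate}
Fix an open neighborhood $\Omega$ of $0\in\RR^p\times V\times W$ on which these
are defined. Let $Z:=\{(x,v,w)\in\Omega:v\in\sigma(x,w)\}$. Let $\cM$ be the
set of points of $Z$ which minimize $J$ among the points of $Z$ with the same
$x$.
\end{df}

A complex parameter $\zeta$ is treated as two real ones by writing
$\zeta=x'+ix''$, an expression which is holomorphic in $(x',x'')\in\CC^2$. In
particular we may \emph{freeze} finitely many coordinates of $w$, that is, move
them into $x$. Freezing coordinates or shrinking $\Omega$ can only enlarge
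$\cM$ near $0$.

\begin{thm}[Reduction theorem]\label{t.red}
For every problem, $\cM$ is tame near $0$.
\end{thm}

We first record the first order conditions.

\begin{lem}\label{l.first}
Suppose that $\sigma$ is transversal, that $\sum_jv_j(0,w)=0$, and that
$0\in\cM$. Write $\partial_vJ(0)=\re\ell_0$ with $\ell_0\in V^*$. Then
$\partial_wJ(0)=0$ and $\max_j|\ell_0(v_j(0,w))|=O(\|w\|^2)$.
\end{lem}

\begin{proof}
Minimality and transversality give
$\re\ell_0(v_j(0,w))+\partial_wJ(0)w\geq-C\|w\|^2$. Averaging over $j$ shows
that $\partial_wJ(0)=0$. Now apply Lemma \ref{l.basic}(4).
\end{proof}

The lemma suggests giving $v$ and $w$ weight one and $\ell_0(v)$ weight two.
We will magnify the problem with these weights, at the scale on which the
sheets of $\sigma(x,\cdot)$ separate, and show that the degree drops.

\begin{proof}[Proof of Theorem \ref{t.red}]
Assume the theorem for all degrees less than $m$. By Lemma \ref{l.shear}, a
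linear change of variables lowers the degree of a problem which is not
transversal. Hence
\begin{equation}\label{e.ind}
\begin{gathered}
\text{the theorem holds for problems of degree less than $m$,}\\
\text{and for problems of degree $m$ which are not transversal.}
\end{gathered}
\end{equation}
(For $m=1$ there are no such problems.) Consider a transversal problem of
degree $m$. We may assume that $0$ is in the closure of $\cM$. Then $0\in\cM$,
because $\sigma$ and $J$ are continuous.

\emph{Step 1. Centering.} Let $\bar v(x,w)$ be the mean of $\sigma(x,w)$, and
take $v-\bar v(x,w)$ as the new coordinate $v$. This preserves transversality
and weak continuity. It changes $Q$ by a linear substitution and by adding
$\partial_vJ(0)$ applied to the quadratic term of $\bar v(0,\cdot)$, which is
weakly continuous. So $Q$ remains a Legendre form. From now on
$\sum_jv_j(x,w)=0$, and Lemma \ref{l.first} applies.

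Let $\alpha=(a,b)$ range over the pairs of nonnegative integers with
$1\leq a+b\leq m$, and put $k=k_\alpha:=a+2b\leq2m$. By transversality and
Lemma \ref{l.first}, the function
$\sum_jv_j(0,w)^{\otimes a}\,\ell_0(v_j(0,w))^b$ is $O(\|w\|^k)$. Let
$T_\alpha$ be its Taylor term of degree $k$, a weakly continuous polynomial.

After freezing finitely many coordinates, there are $c,C>0$ such that
\begin{equation}\label{e.coercive}
Q(v,w)\geq2c\|w\|^2-C|v|^2,\qquad Q(v,0)\leq C|v|^2.
\end{equation}
Let $C_0$ be a constant for which Eq.~\eqref{e.newton} holds both in $V$ and
in $\CC$. Fix $\Lambda\geq3$ so large that
\begin{equation}\label{e.Lambda}
2(1+2C)C_0^2(3/\Lambda)^{1/m}<c.
\end{equation}
Freeze finitely many further coordinates so that $\|T_\alpha\|<1/\Lambda$ for
all $\alpha$. This does not affect Eq.~\eqref{e.coercive}.

Since $\partial_wJ(0)=0$ and $Q(0,\cdot)$ is coercive, the implicit function
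theorem gives a real analytic $w^*(x)$ with $w^*(0)=0$ and
$\partial_wJ(x,0,w^*(x))=0$. Its power series extends it to a holomorphic map
from a neighborhood of $0\in\CC^p$ to $W$. Take $w-w^*(x)$ as the new
coordinate $w$, and subtract $J(x,0,0)$ from $J$. Then
\[
J(x,v,w)=\re\ell_x(v)+R(x,v,w),
\]
where $R=O(|v|^2+\|w\|^2)$ and $\ell_x\in V^*$ is analytic in $x$. We extend
$\ell_x$ holomorphically as well. Near $0$,
\begin{equation}\label{e.R}
R(x,v,w)\geq c\|w\|^2-2C|v|^2,\qquad R(x,v,0)\leq2C|v|^2.
\end{equation}

\emph{Step 2. The scale of the minimizers.} Expand
\[
s_\alpha(x,w):=\sum_jv_j(x,w)^{\otimes a}\,\ell_x(v_j(x,w))^b
=\sum_{i\geq0}s_{\alpha,i}(x)(w),
\]
where $s_{\alpha,i}$ is a holomorphic function of $x$ with values in the Banach
space of bounded homogeneous polynomials of degree $i$. We have
$s_{\alpha,i}(0)=0$ for $i<k$ and $s_{\alpha,k}(0)=T_\alpha$. Define
\[
r(x):=\max_{\alpha}\max_{i<k_\alpha}\|s_{\alpha,i}(x)\|^{1/(k_\alpha-i)},
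\qquad
\delta(x,w):=\max_{v\in\sigma(x,w)}\max\big(|v|,|\ell_x(v)|^{1/2}\big).
\]
Near $0$ we have
\begin{equation}\label{e.size}
|s_\alpha(x,w)|\leq\sum_{i<k}r(x)^{k-i}\|w\|^i+\frac{\|w\|^k}{\Lambda},
\qquad
\delta\leq C_0\max_\alpha|s_\alpha|^{1/k_\alpha}.
\end{equation}
Let $(x,v,w)\in\cM$ be close to $0$. Comparing it with a point $(x,v',0)\in Z$
and using Eq.~\eqref{e.R}, we get
\[
c\|w\|^2\leq(1+2C)\big(\delta(x,w)^2+\delta(x,0)^2\big).
\]
Suppose that $\|w\|>\Lambda r(x)$. By Eq.~\eqref{e.size}, both
$|s_\alpha(x,w)|$ and $|s_\alpha(x,0)|$ are at most $(3/\Lambda)\|w\|^k$. Then
$\delta(x,w)$ and $\delta(x,0)$ are at most $C_0(3/\Lambda)^{1/(2m)}\|w\|$,
which contradicts Eq.~\eqref{e.Lambda}. Hence $\|w\|\leq\Lambda r(x)$. By
Eq.~\eqref{e.size} again,
\begin{equation}\label{e.apriori}
|v|+|\ell_x(v)|^{1/2}+\|w\|\leq C'r(x)\quad\text{on $\cM$ near $0$.}
\end{equation}
In particular the points of $\cM$ near $0$ with $r(x)=0$ have the form
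$(x,0,0)$, and they form a tame set. If $r\equiv0$, as happens when $m=1$, the
proof is complete.

\emph{Step 3. Magnification.} Otherwise apply Lemma \ref{l.monomial} to the
functions $s_{\alpha,i}$, $i<k_\alpha$, with the integers $k_\alpha-i$. Fix one
of the resulting maps $\varphi$. Thus
\begin{equation}\label{e.divide}
s_{\alpha,i}\circ\varphi=\mu^{k_\alpha-i}\tilde s_{\alpha,i}\quad(i<k_\alpha),
\qquad\text{and the $\tilde s_{\alpha,i}$ have no common zero.}
\end{equation}
On $K$ the functions $r\circ\varphi$ and $\mu$ are comparable. For $y$ near $K$
and $(v,h,w)\in V\times\CC\times W$, put
\[
\beta(y,v,h,w):=(\varphi(y),\mu(y)v,\mu(y)w).
\]
Let $\cN$ be the set of $(y,v,h,w)$ such that
\[
y\in K,\quad\mu(y)>0,\quad\beta(y,v,h,w)\in\cM,\quad
\mu(y)h=\ell_{\varphi(y)}(v).
\]
The finitely many sets $\beta(\cN)$ cover the part of $\cM$ near $0$ where
$r>0$. The map $\beta$ is analytic, so it takes tame sets to tame sets. It
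therefore suffices to verify the hypothesis of Lemma \ref{l.compact} for $\cN$
and $f=\|\beta\|$.

Let $(y_\nu,u_\nu)\in\cN$, where $u_\nu=(v_\nu,h_\nu,w_\nu)$, and suppose that
$\beta(y_\nu,u_\nu)\to0$. By Eq.~\eqref{e.apriori} the $u_\nu$ are bounded.
After passing to a subsequence, $y_\nu\to y_0$ and
$u_\nu\rightharpoonup u_0=(v_0,h_0,w_0)$. We have $\varphi(y_0)=0$, and
$\mu(y_0)=0$ because $r(0)=0$.

For complex $y$ near $y_0$ with $\mu=\mu(y)\neq0$, define an $m$-valued map
into $V\times\CC$ by
\[
\tilde\sigma(y,w):=\big[\big(\mu^{-1}v_j,\ \mu^{-2}\ell_{\varphi(y)}(v_j)\big)
\big]_j,\qquad v_j=v_j(\varphi(y),\mu w).
\]
The components of its power sums are
\begin{equation}\label{e.tilde}
\mu^{-k}s_\alpha(\varphi(y),\mu w)=\sum_{i<k}\tilde s_{\alpha,i}(y)(w)
+\sum_{i\geq k}\mu^{i-k}s_{\alpha,i}(\varphi(y))(w).
\end{equation}
Given any ball in $W$, the right side is bounded and holomorphic for $w$ in the
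ball and all $y$ near $y_0$. Since the power sums embed $(V\times\CC)^{(m)}$ as
a closed set, $\tilde\sigma$ extends across $\{\mu=0\}$ as an $m$-valued
holomorphic map. Its values sum to zero. It is weakly continuous in $w$ when
$\mu\neq0$, and by uniform convergence also when $\mu=0$.

Similarly, for real $y$ the function
\[
\tilde J(y,v,h,w):=\re h+\mu^{-2}R(\varphi(y),\mu v,\mu w)
\]
extends analytically across $\{\mu=0\}$. As $y\to y_0$ it converges, uniformly
on bounded sets, to
\[
\tilde J(y_0,v,h,w)=\re h+Q(v,w).
\]
On the graph of $\tilde\sigma$ we have $J\circ\beta=\mu^2\tilde J$. So for $y$
near $y_0$, the points of $\cN$ in a given bounded set minimize
$\tilde J(y,\cdot)$ on the part of the graph of $\tilde\sigma(y,\cdot)$ which
lies in that set.

\emph{Step 4. Strong convergence.} By uniform convergence in
Eq.~\eqref{e.tilde} and weak continuity, $u_0$ lies on the graph of
$\tilde\sigma(y_0,\cdot)$. Every point $u'$ of this graph is a norm limit of
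points of the graphs of $\tilde\sigma(y_\nu,\cdot)$. Hence minimality gives
\[
\limsup_\nu\tilde J(y_0,u_\nu)\leq\tilde J(y_0,u').
\]
The function $\tilde J(y_0,\cdot)$ is the sum of $Q(0,w)$, which is the square
of an equivalent real Hilbert norm on $W$, and a weakly continuous function.
Taking $u'=u_0$ we conclude that $u_\nu\to u_0$ in norm. Taking $u'$ arbitrary
we then see that $u_0$ minimizes $\tilde J(y_0,\cdot)$ on the graph.

\emph{Step 5. The degree drops.} Move the origin to $(y_0,u_0)$. The cluster of
$\tilde\sigma$ at this point and the function $\tilde J$ form a problem of
degree at most $m$. Its set of minimizers contains the origin, and contains
$\cN$ near the origin. In view of \eqref{e.ind}, it only remains to exclude
that this problem has degree $m$ and is transversal.

Suppose that it is. Then all values of $\tilde\sigma(y_0,w_0)$ equal
$(v_0,h_0)$. They sum to zero, so $(v_0,h_0)=0$. Lemma \ref{l.first} shows that
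$w_0$ is a critical point of $Q(0,\cdot)$, so $w_0=0$. The derivative of
$\tilde J(y_0,\cdot)$ at $u_0=0$ is $\re h$. By transversality and Lemma
\ref{l.first}, the values $(v,h)$ of $\tilde\sigma(y_0,w)$ satisfy
$|v|=O(\|w\|)$ and $|h|=O(\|w\|^2)$. So at $y=y_0$ the right side of
Eq.~\eqref{e.tilde} is $O(\|w\|^k)$. This means that
$\tilde s_{\alpha,i}(y_0)=0$ for all $\alpha$ and all $i<k_\alpha$, which
contradicts Eq.~\eqref{e.divide}.
\end{proof}

\section{The subanalyticity theorem}\label{s.6}

\begin{proof}[Proof of Theorem \ref{t.sub}]
Let $\cN\subset\mathcal P$ be the set of all minimizers. We first show that
$\cN$ is tame near each $\gamma_0\in\cN$. Use the coordinates of Section
\ref{s.3}. By Proposition \ref{p.end} and Lemma \ref{l.slice}, there is an
$n$-dimensional $V\subset\cU$ such that $v=0$ is an isolated solution of
$E(x_0,u_0+v)=\gamma_0(1)$. Put $W:=V^\perp$. By Corollary \ref{c.zeros} and
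Lemma \ref{l.weak}, the small solutions $v$ of
\[
E(x,u_0+v+w)=y
\]
form a multivalued holomorphic map of $(x,y,w)$ which is weakly continuous in
$w$. By Proposition \ref{p.end}(3), this map and the energy form a problem with
parameter $(x,y)$. Theorem \ref{t.red} shows that $\cN$ is tame near
$\gamma_0$.

Next, a sequence of minimizers whose endpoints converge has a subsequence which
converges in $\mathcal P$ to a minimizer \cite{Ag1}. Indeed, closed balls are
compact by completeness, so a subsequence converges uniformly to a minimizer
$\gamma_0$. In frames along $\gamma_0$ the controls converge weakly. The
energies converge because $d$ is continuous. Since
$\int\langle a(\gamma_0)u,u\rangle\,dt$ is the square of an equivalent Hilbert
norm, the controls converge strongly.

By Lemma \ref{l.compact}, each point of $M\times M$ has a neighborhood $O$ such
that the minimizers with endpoints in $O$ lie in a finite union
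$\bigcup_i\Phi_i(K_i)\subset\mathcal P$. The set
\[
S:=\Big\{(\gamma(0),\gamma(1),J(\gamma)):\gamma\in\bigcup_i\Phi_i(K_i)\Big\}
\]
is a finite union of analytic images of cubes, so it is compact and
subanalytic. For $(x,y)\in O$ we have $d(x,y)^2=\min\{r:(x,y,r)\in S\}$.
Subanalytic sets are stable under intersections, projections of relatively
compact sets and, by Gabrielov's theorem, complements \cite[Section 3]{BM}.
Hence the graphs of $d^2$ and $d$ are subanalytic over $O$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.sub}]
A continuous subanalytic function is real analytic outside a closed, nowhere
dense, subanalytic set; see \cite{Tam} or \cite[Section 7]{BM}. Let $\Sigma$ be
such a set for $\psi:=d(x,\cdot)^2$, enlarged to contain $x$. A minimizer from
$x$ to $y\notin\Sigma$ is an unconstrained minimum of $J-\psi\circ E$. So it is
the normal geodesic with final covector $\psi'(y)$. It is therefore unique and
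depends smoothly on $y$. This gives a smooth right inverse of $E$, so $E'$ is
onto at that minimizer. Item (2) follows from the triangulation and
trivialization theorems for compact subanalytic sets and families
\cite[Section 4]{DM}.
\end{proof}

\section{Heat kernel bounds}\label{s.7}

\subsection{Holomorphic images of Gaussian measures}

Let $Y$ be a complex manifold of dimension $n$. Suppose that $Y$ has a
holomorphic $\CC^n$-valued one-form $\theta$ which is invertible on each
tangent space, and give $Y$ the metric and volume defined by $\theta$. For a
holomorphic map $F$ from a Hilbert space to $Y$, put
\[
\Gamma_F(z):=\det\big(\theta F'(z)\,(\theta F'(z))^*\big).
\]
Let $\xi$ be the Gaussian vector in $\CC^N$ with density
$\pi^{-N}e^{-|z|^2}$, where $N>n$.

\begin{prop}\label{p.density}
Let $F:\CC^N\to Y$ be holomorphic, with $\Gamma_F\not\equiv0$ and
$\Gamma_F(z)\leq Ce^{C|z|}$. Then $F(\xi)$ has a density $p$ such that, for
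every regular value $y$ of $F$ and every $u\in F^{-1}(y)$,
\[
p(y)\geq\pi^{-n}\exp\big(-|u|^2-\EE\log\Gamma_F(u+\xi)\big).
\]
\end{prop}

\begin{proof}
The real Jacobian of $F$ is $\Gamma_F$, which vanishes only on a null set. By
the coarea formula we may take
\begin{equation}\label{e.coarea}
p(y)=\pi^{-N}\int_{F^{-1}(y)}e^{-|z|^2}\,\Gamma_F(z)^{-1}\,d\mathrm{vol}(z).
\end{equation}
Let $Z$ be the component of $F^{-1}(y)$ through $u$. It is a closed complex
submanifold of dimension $k=N-n$, hence complete and minimal. For smooth $f$
on $\CC^N$, the function $\frac14\Delta_Zf$ is the trace of the complex Hessian
of $f$ on $TZ$. Let $X_s$ be the diffusion on $Z$ generated by
$\frac14\Delta_Z$ with $X_0=u$. Since $\Delta_Zz=0$ and
$\frac14\Delta_Z|z|^2=k$, it does not explode and is a square integrable
martingale in $\CC^N$.

By the theorem of Cheng, Li and Yau \cite{CLY}, the heat kernel of a complete
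minimal submanifold of Euclidean space is at most the Euclidean heat kernel of
the same dimension, evaluated at the extrinsic distance. So the density of
$X_1$ on $Z$ is at most $\pi^{-k}e^{-|z-u|^2}$. Let
$\psi:=\log(\varepsilon+\Gamma_F)$ with $\varepsilon>0$. By
Eq.~\eqref{e.coarea}, Jensen's inequality and $\EE X_1=u$,
\[
\pi^ne^{|u|^2}p(y)\geq
\EE\exp\big(-2\re\langle X_1-u,u\rangle-\psi(X_1)\big)
\geq\exp\big(-\EE\psi(X_1)\big).
\]

By the Cauchy--Binet formula $\Gamma_F$ is a sum of squared moduli of
holomorphic functions. So $\psi$ is plurisubharmonic, and so is
$f(s,\cdot):=\EE\psi(\cdot+\sqrt{1-s}\,\xi)$. Hence
\[
\partial_sf+\tfrac14\Delta_Zf\leq\partial_sf+\tfrac14\Delta_{\CC^N}f=0.
\]
Thus $f(s,X_s)$ is a local supermartingale which is bounded below, and
$\EE\psi(X_1)\leq f(0,u)=\EE\psi(u+\xi)$. Let $\varepsilon\downarrow0$.
\end{proof}

\subsection{Passage to the heat kernel}

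Let $G$ be as in Notation \ref{n.1.2} and $\cU:=L^2([0,1];\mathfrak h)$. Let
$\gamma_u$ be the path from $\mathbf e$ with left logarithmic derivative $u$,
and put $E(u):=\gamma_u(1)$. For $N$ a power of two, let $\cU_N\subset\cU$
consist of the functions which are constant on the intervals
$((j-1)/N,j/N)$. Let $\xi_N$ be the Gaussian vector in the Hermitian space
$\cU_N$, normalized as above. Then $E(\sqrt t\,\xi_N)$ is a product of $N$
exponentials of independent Brownian increments in $\mathfrak h$ of duration
$t/N$. It converges in law to $g(t)$ \cite[Section 4.8]{McK}.

\begin{lem}\label{l.limit}
Let $\theta$ be a form on $G$ as above whose volume is the chosen Haar measure,
and assume that $\Gamma_E(u)\leq Ce^{C\|u\|}$. Fix $t>0$. Let $\Psi$ be a
positive continuous function such that, for each $R>0$ and all large $N$,
\[
\EE\log\Gamma_E(u+\sqrt t\,\xi_N)\leq\log\Psi(R)
\quad\text{for all }u\in\cU_N\text{ with }\|u\|\leq R.
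\]
Then $\rho_t(x)\geq(\pi t)^{-n}e^{-d(x)^2/t}/\Psi(d(x))$ for all $x\in G$.
\end{lem}

\begin{proof}
Let $R>d(x)$, and choose $u$ with $E(u)=x$ and $\|u\|<R$. By Lemma
\ref{l.slice}, $E$ is a finite map near $u$ on an affine $n$-plane through $u$.
So $E'$ is onto at points arbitrarily close to $u$. This is an open condition.
Hence there are $N_0$ and $u'\in\cU_{N_0}$, with $u'$ as close to $u$ as we
like, such that $\|u'\|<R$ and $E|_{\cU_{N_0}}$ is a submersion at $u'$. For all
$N\geq N_0$, every point of a fixed neighborhood $O$ of $E(u')$ then has a
preimage in $\cU_N$ of norm less than $R$.

Apply Proposition \ref{p.density} to $F(z):=E(\sqrt t\,z)$ on $\cU_N$, noting
that $\Gamma_F(z)\leq t^n\Gamma_E(\sqrt t\,z)$. By Sard's theorem, for large
$N$ the density of $E(\sqrt t\,\xi_N)$ is at least
$(\pi t)^{-n}e^{-R^2/t}/\Psi(R)$ almost everywhere on $O$. By convergence in
law and continuity, the same bound holds for $\rho_t$ on $O$. Let $u'\to u$ and
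then $R\downarrow d(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.heat}]
Extend the inner product from $\mathfrak h$ to $\mathfrak g$, and let $\theta$
be the right Maurer--Cartan form. The normalization of Haar measure only
affects the constants. We have
$\theta E'(u)h=\int_0^1\Ad_{\gamma_u(s)}h(s)\,ds$, and therefore
\[
\Gamma_E(u)\leq\int_0^1\|\Ad_{\gamma_u(s)}\|_{HS}^{2n}\,ds\leq Ce^{C\|u\|}.
\]
The integrand is a linear function of $\Pi(\gamma_u(s))$, where $\Pi$ is the
representation $(\Ad\otimes\overline{\Ad})^{\otimes n}$.

Let $\gamma$ have control $u+\sqrt t\,\xi_N$, where $u\in\cU_N$,
$\|u\|\leq R$ and $N\geq R^2+t$. For fixed $s$ we can write
$\gamma(s)=\prod_{j\leq N}\exp(a_j+\eta_j)$. Here $|a_j|\leq1$,
$\sum|a_j|\leq R$, and the $\eta_j$ are independent centered Gaussian vectors
with covariance at most $(t/N)I$. By independence and Taylor's formula,
\[
\EE\,\Pi(\gamma(s))=\prod_j(I+B_j),\qquad\|B_j\|\leq C(|a_j|+t/N).
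\]
The product has norm at most $e^{C(R+t)}$. By Jensen's inequality, Lemma
\ref{l.limit} applies with $\Psi(R)=Ce^{C(R+t)}$. This proves
Eq.~\eqref{e.heat}.

If $G$ is nilpotent, Engel's theorem gives a basis in which $\Pi-I$ is strictly
upper triangular on all of $G$. The $B_j$ are then strictly upper triangular.
So only products of boundedly many $B_j$ survive in the expansion, and we may
take $\Psi(R)=C(1+R+t)^C$. On a complex Carnot group the dilations reduce
Eq.~\eqref{e.carnot} to the case $t=1$. There the lower bound has just been
proved, and the upper bound $\rho_1\leq C(1+d)^Ce^{-d^2}$ is in \cite{Sik}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.heis}]
Let $\theta$ be the differential of the linear coordinates on
$PH\times\mathbf C$. Write controls as $u=(u^1,u^0)$, with values in
$PH\times\mathbf C$. An integration by parts gives
\[
E'(u)h=\Big(\int_0^1h^1\,ds,\ \int_0^1\big(h^0+\omega(A_s,h^1)\big)\,ds\Big),
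\qquad A_s:=\frac12\int_0^1\operatorname{sgn}(s-s')\,u^1(s')\,ds'.
\]
Put $\Omega_s:=\omega(A_s,\cdot)|_{PH}$. The diagonal blocks of $E'(u)E'(u)^*$
are $I$ and $I+\int_0^1\Omega_s\Omega_s^*\,ds$. By Fischer's determinant
inequality and the inequality of the means,
\[
\Gamma_E(u)\leq\Big(1+\frac1l\int_0^1\|\Omega_s\|_{HS}^2\,ds\Big)^l.
\]
For the control $u+\sqrt t\,\xi_N$ with $\|u\|\leq R$, the vector $A_s$ has mean
of norm at most $R/2$ and covariance at most $(t/4)I$. Hence
$\EE\|\Omega_s\|_{HS}^2\leq\|\omega\|_2^2(R^2+t)/4$. By concavity of the
logarithm, Lemma \ref{l.limit} applies with
$\Psi(R)=\big(1+\|\omega\|_2^2(R^2+t)/(4l)\big)^l$.
\end{proof}

\section{Future directions and questions}\label{s.8}

The arguments above leave the following questions open.

\begin{enumerate}
\item Theorems \ref{t.normal} and \ref{t.sub} concern finite dimensional
manifolds, but Proposition \ref{p.mult} and Theorem \ref{t.red} require only
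that the number of nonlinear constraints be finite. What do they yield for the
Cameron--Martin subgroups of infinite-dimensional complex nilpotent groups of
higher step?
\item Can the normal covectors of the minimizers with endpoints in a compact
set be chosen in a bounded set?
\item Is it true, for every point $x$ of a complex Lie group, that
\[
\rho_t(x)\sim c\,t^{-a}|\log t|^{b}e^{-d(x)^2/t}\quad\text{as }t\to0,
\]
with $a$ rational and $b$ a nonnegative integer? A version of Theorem
\ref{t.red} for Wiener integrals might decide this.
\end{enumerate}

\end{document}
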